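\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Combinatorial averages near $L^1$]{Combinatorial averages near $L^1$ and the sharp range of multilinear maximal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the behavior near $L^1$ of the multilinear ergodic averages attached to an arbitrary integer matrix. An explicit rank condition decides which of three things happens. The averages converge on $L^1$; or they converge on $L(\log L)^\alpha$ for large $\alpha$ and diverge for small $\alpha>0$; or they diverge on $L^p$ for some $p>1$. We also enlarge the range of the maximal inequalities of \cite{DTT}, and show that for almost every real matrix the new range is optimal up to its boundary.
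\end{abstract}
\maketitle

\section{Introduction}

Averages along linear patterns entered ergodic theory with Furstenberg's proof \cite{Fu} of Szemer\'edi's theorem. This paper asks how large the functions in such averages may be.

Let ${\bf X}=(X,\Sigma,\mu,T)$ be an invertible probability preserving system, and let $A$ be an $n\times m$ integer matrix with rows $a_1,\dots,a_n$. We study the averages
\begin{equation}\label{avg}
\frac1{N^m}\sum_{t\in\{1,\dots,N\}^m}\prod_{i=1}^n f_i(T^{a_i\cdot t}x).
\end{equation}
Furstenberg's averages are the case $m=1$, $a_i=i$. The averages on $m$ dimensional cubes have as rows the nonzero vectors of $\{0,1\}^m$.

Write $T^*_{A,{\bf X}}$ for the supremum of \eqref{avg} over $N$, with $|f_i|$ in place of $f_i$. Its counterpart on the line makes sense for every real matrix:
$$T^*_A(f_1,\dots,f_n)(x)=\sup_{r>0}\frac1{r^m}\int_{[-r,r]^m}\prod_{i=1}^n|f_i(L_i)|\,dt,\qquad L_i=x+a_i\cdot t.$$
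We say that $A$ is in general position if any $m+1$ of the forms $x,L_1,\dots,L_n$ are linearly independent.

For bounded functions, almost everywhere convergence was proved by Bourgain \cite{Bo} for the bilinear averages and by Assani \cite{As} for cubes. The preprint \cite{OA} treats Furstenberg's averages in mixing systems. Passing to $f_i\in L^{p_i}$ requires a maximal inequality. For $A$ in general position and $p_i>1$, H\"older's inequality and the Hardy--Littlewood theorem give one when $\sum1/p_i<m$. Lacey \cite{La} reached $1/p_1+1/p_2<3/2$ in the bilinear case, and Demeter, Tao and Thiele \cite{DTT} reached $\sum 1/p_i<m+\frac12$ in general. Both proofs use time-frequency analysis.

In the other direction, Demeter \cite{De}, building on work of Christ \cite{Ch}, showed that Furstenberg's averages with $n\ge3$ and the averages on cubes with $m\ge3$ diverge on $L^p$ for some $p>1$. He left two points open. One is whether linear dependence among the $L_i$ always leads to such divergence. The other is the behavior of the bilinear averages and of the averages on squares, where his constructions do not apply; for the former he anticipated divergence near $L^1$. Assani and Buczolich \cite{AB} later found bilinear divergence on $L^1$ itself. Alves and Grafakos \cite{AG} recently showed that the bilinear maximal function is not of restricted weak type $(1,1,\frac12)$.

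Theorem \ref{main} settles both points by classifying all integer matrices. Dependence leads to divergence on some $L^p$, $p>1$, unless the average factors into averages with independent forms. For the bilinear averages and for squares, the transition to divergence takes place at a positive power of the logarithm. Theorem \ref{range} gives maximal inequalities for every real matrix. In general position the range is $\sum1/p_i<m+1$, and Theorem \ref{sharp} shows that $m+1$ cannot be increased. We do not find the exact critical exponent for Furstenberg's averages with $n\ge3$ or for cubes with $m\ge3$. Theorem \ref{examples} locates it within factors $O(\log\log n)$ and $2$, respectively.

The positive results use no wave packets. We estimate high moments of an adjoint operator by ordering the scales, in the spirit of C\'ordoba and Fefferman \cite{CF} and of the return times argument in \cite{BFKO}. The finest scale is removed with the weighted inequality of Fefferman and Stein \cite{FS}. The $L^p$ counterexamples develop those of \cite{Ch} and \cite{De}, which come from the sum-difference problem \cite{KT}.

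\section{Main results}

Let $I\subset\{1,\dots,n\}$. Take the finest partition of $I$ for which the span of $\{a_i\}_{i\in I}$ is the direct sum of the spans of the classes. We call its classes the \emph{blocks} of $I$; they are the connected components of the matroid of these rows. We call $I$ \emph{free} if the forms $L_i$ are linearly independent within each block, and we call $A$ free if $\{1,\dots,n\}$ is.

Subsets of free sets are free. A block $B$ of a free set is either a singleton or carries, up to scalars, exactly one relation
\begin{equation}\label{circuit}
\sum_{i\in B}c_ia_i=0,\qquad\text{where all }c_i\ne0\text{ and }\sum_{i\in B}c_i\ne0 .
\end{equation}

We say that \eqref{avg} \emph{converges on} a function space $Y$ if it converges a.e.\ in every system, for all $f_i\in Y$. It \emph{diverges on} $Y$ if in every aperiodic ergodic system there are $f_i\in Y$ for which its upper limit is $\infty$ a.e.

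\begin{theorem}\label{main}
Let $A$ be an $n\times m$ integer matrix.
\begin{enumerate}
\item[(i)] If all blocks are singletons, \eqref{avg} converges on $L^1$.
\item[(ii)] If $A$ is free and has a block of size $k\ge2$, then \eqref{avg} converges on $L(\log L)^\alpha$ for some $\alpha=\alpha(n)$. It diverges on $L(\log L)^\alpha$ for every $0\le\alpha<1/k$.
\item[(iii)] If $A$ is not free, \eqref{avg} diverges on $L^p$ for $1\le p<1+\frac1{5n}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The bilinear averages and the averages on squares fall under (ii), with $k=2$ and $k=3$. So do the forms $x+t_1$, $x+2t_1$, $x+t_2$, $x+2t_2$, although they are linearly dependent.
\end{remark}

The convergence in (ii) rests on the following endpoint inequality. Constants may depend on $A$ throughout.

\begin{proposition}\label{endpoint}
Let $A$ be a free real matrix. There is $\alpha_0=\alpha_0(n)$ such that, whenever $\|f_i\|_1\le s\beta_i$ and $\|f_i\|_\infty\le H_i$,
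$$\Big|\Big\{T^*_A(f_1,\dots,f_n)>C\prod_{i=1}^n\beta_i\log^{\alpha_0}(2+H_i/\beta_i)\Big\}\Big|\le s .$$
\end{proposition}

We write $\rho I$ for the concentric dilate of an interval and $M$ for the uncentered Hardy--Littlewood operator. $M_{\mathcal B}$ is the maximal operator over a finite family $\mathcal B$ of intervals. For $1<p\le2$ and $q\ge1$ we have
\begin{equation}\label{FS}
\int(M_{\mathcal B}F)^p\,u\lesssim p'\int|F|^p\,M_{\mathcal B}u,
\end{equation}
\begin{equation}\label{dil}
\Big\|\sum_I1_{CI}\Big\|_q\lesssim q\Big\|\sum_I1_I\Big\|_q .
\end{equation}
The first is the inequality of \cite{FS}. Its proof works for any $\mathcal B$, because a finite family of intervals has a subfamily with the same union and overlap at most two. The second follows from the maximal theorem by duality.

Fix a real $b\ne0,1$ and put $\kappa=1-b$. For $x$ in an interval $J$, let
$$S_J(f,g)(x)=\frac1{|J|}\int_Jf(bw+\kappa x)\,g(w)\,dw .$$
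Given $f\ge0$, call $J$ \emph{$f$-good} if $f$ has average at most $1$ on every interval containing $J$.

\begin{lemma}\label{moments}
Let $0\le f\le\Lambda$, with $\Lambda\ge1$. Let $\mathcal I$ be a finite family of $f$-good dyadic subintervals of $[0,1)$ with $\sum_{I\in\mathcal I}1_I\le K$, and let $G_I\subset I$ be pairwise disjoint. Then the function
$$D(w)=\sum_{I\in\mathcal I}\frac{1_I(w)}{|I|}\int_{G_I}f(bw+\kappa x)\,dx$$
satisfies $\|D\|_q\lesssim q^3\log^2(qK\Lambda)$ for every integer $q\ge2$.
\end{lemma}

\begin{proof}
For $1\le\rho\le2$, define $D_\rho$ by replacing $1_I$ with $1_{\rho I}$, and set $m_j(\rho)=\int D_\rho^j$. Goodness gives $m_1(2)\lesssim\sum|G_I|\le1$. Put
$$\eta=c/q,\qquad\tau=(C_1qK\Lambda)^{-q},\qquad L=\log(\Lambda^q/\tau),$$
with $c$ small and $C_1$ large. It suffices to prove, for $1\le j<q$ and $\rho+C_0\eta\le2$, that
\begin{equation}\label{rec}
m_{j+1}(\rho)\lesssim qL^2\big(m_j(\rho+C_0\eta)+1\big).
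\end{equation}
Indeed, iteration then gives $m_q(1)\le(CqL^2)^q$.

Expand $D_\rho^{j+1}$ as a sum over intervals $I_1,\dots,I_j,I$. At the cost of a factor $j+1$, we may assume $|I|\le\ell:=\min|I_i|$. For fixed $I_1,\dots,I_j$ and $z\in\R^j$, write
$$\omega(z)=\prod_i1_{G_{I_i}}(z_i),\qquad\varphi(z,w)=\prod_if(bw+\kappa z_i),$$
and let $W_\rho=\bigcap_i\rho I_i$ and $v=\prod_i|I_i|$. The contribution of this tuple to $m_j(\rho)$ is $v^{-1}\iint_{w\in W_\rho}\omega\varphi$. Its contribution to $m_{j+1}(\rho)$ is $v^{-1}$ times
$$\sum_{|I|\le\ell}\iint_{w\in W_\rho\cap\rho I}\omega(z)\varphi(z,w)\,\frac1{|I|}\int_{G_I}f(bw+\kappa x)\,dx\,dw\,dz .$$

Each $w$ lies in $\rho I$ for $O(\log q)$ intervals with $\eta\ell<|I|\le\ell$. For each of them the normalized integral in $x$ is $O(1)$, by goodness. These terms are acceptable in \eqref{rec}.

For the remaining terms, let $\mathcal B=\{CI:I\in\mathcal I,\ |I|\le\eta\ell\}$. Let $W'\subset W''\subset W'''$ denote sets $W_{\rho+C\eta}$ with successively larger constants. Substitute $z=h+x\one$ and $y=bw+\kappa x$, where $\one=(1,\dots,1)$. The product of all the copies of $f$ becomes
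$$F_h(y)=f(y)\prod_if(y+\kappa h_i).$$
Since the $G_I$ are disjoint, the remaining terms are bounded by a constant times
$$\int_{\R^j}\int_{W'}\omega(h+x\one)\,M_{\mathcal B}F_h(x)\,dx\,dh .$$

Take $p=1+1/L$. Then $M_{\mathcal B}F_h\le\tau+\tau^{1-p}(M_{\mathcal B}F_h)^p$ and $\tau^{1-p}F_h^p\le eF_h$. Apply \eqref{FS}, and then substitute $z=h+y\one$, which turns $F_h(y)$ into $f(y)\varphi(z,y)$. We obtain the bound
\begin{equation}\label{afterFS}
\tau v|W'|+L\iint_{y\in W''}f(y)\varphi(z,y)\,\Omega(z,y)\,dy\,dz,
\end{equation}
where
$$\Omega(z,y)=\sup_{y\in J\in\mathcal B}\frac1{|J|}\int_{|s|\le|J|}\omega(z+s\one)\,ds\le2 .$$

The function $\varphi$ is constant on each line $u\mapsto(z+u\one,\,y-\kappa u/b)$, while $y$ moves with nonzero speed. This lets us average out the factor $f(y)$.

Fix such a line and regard $\omega,\Omega,y$ as functions of $u$. Let $U''$ and $U'''$ be the intervals where $y(u)$ lies in $W''$ and $W'''$. Suppose that $u\in U''$ and $\Omega(u)>\lambda$. Then $u$ is the center of an interval $V\subset U'''$ with
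$$\int_V\omega\ge\lambda|V|/2,\qquad\int_Vf(y(u'))\,du'\lesssim|V|,$$
the second bound being goodness. The covering lemma gives
$$\int_{U''\cap\{\Omega>\lambda\}}f(y(u))\,du\lesssim\min\Big(|U'''|,\ \lambda^{-1}\int_{U'''}\omega\Big).$$
Integrating in $\lambda$ yields
$$\int_{U''}f(y(u))\,\Omega(u)\,du\lesssim\tau|U'''|+L\int_{U'''}\omega .$$

Only lines on which $\omega$ is nonzero somewhere in $U'''$ contribute. On these lines $z_i\in CI_i$ throughout $U'''$, because $|U'''|\lesssim\ell$. Multiplying by $\varphi$ and integrating over the lines, we bound \eqref{afterFS} by a constant times
$$L\tau(C\Lambda)^jv|W_2|+L^2\iint_{y\in W'''}\omega\varphi .$$
Divide by $v$ and sum over the tuples. By \eqref{dil} we have $\sum|W_2|=\int(\sum_I1_{2I})^j\le(CqK)^j$. The choice of $\tau$ now gives \eqref{rec}.
\end{proof}

The dependence on $K$ is only logarithmic. Lemma \ref{scales} in the Appendix shows that $K$ can be taken polynomial in the other parameters, and this leads to the next estimate.

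\begin{lemma}\label{bil}
Let $\mathcal M(f,g)(x)$ be the supremum of $S_J(f,|g|)(x)$ over all $f$-good intervals $J\ni x$. If $0\le f\le\Lambda$, $\Lambda\ge1$ and $1<p\le2$, then
$$\|\mathcal M(f,g)\|_p\lesssim(p')^C\log^5(2\Lambda)\,\|g\|_p,$$
where the exponent $C$ is absolute.
\end{lemma}

\begin{proof}
Every interval lies in an interval of comparable length from one of three shifted dyadic grids, and goodness passes to larger intervals. So we may restrict $J$ to a finite part of one grid. Goodness gives $\mathcal M(f,g)\lesssim\|g\|_\infty$. By Marcinkiewicz interpolation, it is enough to show that for $\lambda\lesssim1$, $\lambda\le\Lambda$,
\begin{equation}\label{rw}
|\{\mathcal M(f,1_E)>\lambda\}|\lesssim\lambda^{-1}\log^5(2\Lambda/\lambda)\,|E| .
\end{equation}

Put $\delta=\lambda/\Lambda$. Only intervals in which $E$ has density greater than $\delta$ matter. We work in each maximal one, rescaled to $[0,1)$. Thus we may assume $E\subset[0,1)$ and $|E|>\delta$.

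Apply Lemma \ref{scales} to $f/\Lambda$ and $1_E$, with accuracy $\delta/2$. After removing a set of measure at most $|E|$, the level set splits into disjoint sets $G_I\subset I$ on which $S_I(f,1_E)>\lambda/2$. The intervals $I$ are good and have overlap $K\lesssim\delta^{-C}$. With $q\approx\log(2/\delta)$, Lemma \ref{moments} gives
$$\frac\lambda2\sum_I|G_I|\le\int_ED\le\|D\|_q|E|^{1-1/q}\lesssim\log^5(2/\delta)\,|E| .$$
This proves \eqref{rw}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{endpoint}]
After a linear change of the variable $t$, the operator $T_A^*$ is at most a constant times the product of the maximal operators of its blocks. Singletons are covered by the weak $(1,1)$ inequality.

Consider a block $\{1,\dots,k\}$ with $k\ge2$, take $f_i\ge0$, and normalize \eqref{circuit} by $\sum c_i=1$. Up to constants, we must average $\prod f_i(y_i)$ over the sets
$$\Big\{y:\ \sum c_iy_i=x,\ |y_i-x|\le r\Big\}.$$
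Some coefficient differs from $1$, say $c_1$. Put $w=\sum_{i\ge2}c_iy_i/(1-c_1)$. Then $y_1=bw+(1-b)x$, with $b=1-1/c_1\ne0,1$. For fixed $w$, the remaining variables form an average of the same kind, centered at $w$, with $k-1$ functions and radius $O(r)$. For a single function this average is just $f_k(w)$.

Suppose that $Mf_i(x)\le1$ for all $i$. Then every interval containing $x$ is good for every $f_i$. At each stage of the above reduction, we can use an interval of length $O(r)$ that contains both $x$ and the current center. After reordering, we get
$$T_A^*(f_1,\dots,f_k)(x)\lesssim\mathcal M\big(f_1,\mathcal M(f_2,\dots,\mathcal M(f_{k-1},f_k)\dots)\big)(x),$$
where each $\mathcal M$ has its own parameter $b$.

Divide $f_i$ by $C\beta_i$, so that the sets $\{Mf_i>1\}$ have total measure a small multiple of $s$. The new functions are bounded by $\Lambda_i=2+H_i/\beta_i$. Choose $p=1+1/\log(e\Lambda_k)$, so that $\|f_k\|_p^p\lesssim s$. Applying Lemma \ref{bil} $k-1$ times, and then Chebyshev's inequality, finishes the proof.
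\end{proof}

\begin{theorem}\label{range}
Let $A$ be a real matrix, and let $\mathcal P(A)\subset[0,1]^n$ be the convex hull of the indicator vectors of its free sets. If $(1/p_1,\dots,1/p_n)\in c\,\mathcal P(A)$ for some $c<1$, then
$$T^*_A:L^{p_1}\times\dots\times L^{p_n}\to L^p,\qquad 1/p=\sum1/p_i .$$
In particular, this holds if
\begin{equation}\label{rank}
\sum_{i\in I}1/p_i<\dim\operatorname{span}\{L_i:i\in I\}\quad\text{for all nonempty }I .
\end{equation}
For integer $A$, the same is true of $T^*_{A,{\bf X}}$ in every system.
\end{theorem}

\begin{proof}
We may drop the functions with $p_i=\infty$. Let $f_i=1_{E_i}$, let $I$ be free, and let $c<c'<1$. Apply Proposition \ref{endpoint} to the indices $i\in I$ with $|E_i|\le s$, and bound the other functions by $1$. The decreasing rearrangement of $T_A^*(f_1,\dots,f_n)$ at $s$ is then $\lesssim\prod_{i\in I}(|E_i|/s)^{c'}$.

Geometric means of these bounds give restricted weak type on all of $c'\mathcal P(A)$, which is a neighborhood of the given point. The multilinear Marcinkiewicz theorem \cite{GK}, applied to linearizations of $T_A^*$, gives the strong type.

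Sets with independent $L_i$ are free. So \eqref{rank} suffices, by Edmonds' description of the independence polytope of a matroid \cite{Ed}. The last assertion follows by transference, as in \cite{DTT}.
\end{proof}

We turn to divergence. The next lemma is a general form of the digit constructions of \cite{Ch} and \cite{De}. The random homomorphism in its proof is a standard device; compare \cite{GR}.

\begin{lemma}\label{crit}
Let $A$ be an integer matrix, and let $d$ be the rank of $\{a_i\}_{i\in I}$. Let $\Gamma$ be a finite set of rational points $(x,t)$ on which $x$ takes $N_0\ge2$ values. Suppose that
$$\sum_{i\in I}\frac1{p_i}\Big(1-\frac{\log|L_i(\Gamma)|}{\log N_0}\Big)>d .$$
Then in every aperiodic ergodic system there are $f_i\in L^{p_i}$ for which \eqref{avg} has upper limit $\infty$ a.e.
\end{lemma}

\begin{proof}
Clear denominators. For large $l$, choose a prime $N\in[N_0^l,2N_0^l]$ and a random homomorphism $\pi:\Z^l\to\Z/N\Z$. Two distinct points of $x(\Gamma)^l$ collide with probability $1/N$. By Cauchy--Schwarz, some $\pi$ maps $x(\Gamma)^l$ onto at least $N/4$ residues.

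Put $E_i=\pi(L_i(\Gamma)^l)$. For each of these residues $x$ there is a $t$ with $x+a_i\cdot t\in E_i$ for all $i\in I$. Hence a proportion at least $N^{-d}$ of all $t\in(\Z/N\Z)^m$ has this property.

Take $g_i=(N/|E_i|)^{1/p_i}1_{E_i}$ for $i\in I$, and $g_i=1$ otherwise. These functions have norm one. On a quarter of the space, their average of length $N$ is at least
$$(2N_0^l)^{-d}\prod_{i\in I}\big(N_0/|L_i(\Gamma)|\big)^{l/p_i}.$$
This grows exponentially in $l$, so Lemma \ref{trans}(b) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Convergence.} For bounded functions this is Lemma \ref{bounded}. In case (i), $T^*_{A,{\bf X}}$ is dominated by a product of ordinary ergodic maximal functions, so convergence extends to $L^1$.

In case (ii), take $\alpha=\alpha_0+4n+2$. Decompose $f_i=\sum_{j\ge1}f_{i,j}$ according to size, with $|f_{i,j}|\le2^j$ and $\|f_{i,j}\|_1\lesssim j^{-\alpha}$. For each tuple $(j_1,\dots,j_n)$, apply Lemma \ref{trans}(a) with $\delta=\delta_0\prod j_i^{-2}$. Outside a set of measure $O(\delta_0)$, all tuples satisfy
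$$T^*_{A,{\bf X}}(f_{1,j_1},\dots,f_{n,j_n})\lesssim\delta_0^{-2n}\prod j_i^{-2}.$$
There the expansion of \eqref{avg} converges uniformly in $N$, and each of its terms has a limit. Now let $\delta_0\to0$.

\emph{Divergence in (ii).} Let the block be $\{1,\dots,k\}$, and take the other functions to be $1$. Choose integer $c_i$ in \eqref{circuit}, and put $c=\sum c_i$, $d_1=1$ and $d_2=\dots=d_k=0$. For a large integer $q$, define on $\T^3$
$$\phi_i(u,v,s)=\begin{cases}q\,1_{[0,1/q]}(c_iu+d_iv),&s\in[\frac{i-1}k,\frac ik),\\ 1,&\text{otherwise.}\end{cases}$$
Each $\phi_i$ has integral one. Consider
$$\E\prod_{i=1}^k\phi_i(u+a_i\cdot U,\ v+a_i\cdot V,\ s+a_i\cdot S),$$
where $U,V,S\in\T^m$ are independent, and each is either uniform or zero. We need three cases.

If only $U$ is uniform, all factors but one equal $1$, and the expectation is $1$.

If all three are uniform, the expectation is again $1$, because the vectors $(c_ia_i,d_ia_i)$ are linearly independent.

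If $U,S$ are uniform and $V=0$, the $k$ arguments of $1_{[0,1/q]}$ are uniform subject to having sum $cu+v$. When $cu+v\in[\frac1{2q},\frac1q]$, they all lie in $[0,1/q]$ with probability $\gtrsim q^{1-k}$. The probability that $s+a_i\cdot S$ lies in the $i$th arc for every $i$ has mean $k^{-k}$ in $s$, since the $L_i$ are independent. So the expectation is $\gtrsim q$ on a set $Z\subset\T^3$ of measure $\gtrsim1/q$.

Now let $g_i=\phi_i^{\otimes q}$ on $\T^{3q}$. The points having some component in $Z$ form a set of measure $\gtrsim1$. Choose an ergodic rotation by picking its coordinates in the order
$$u_1,\dots,u_q,\ s_1,v_1,\ s_2,v_2,\ \dots,$$
each sufficiently small in terms of the earlier ones. For each $j$ there is then a length $N_j$ over which the orbit is nearly equidistributed in the coordinates up to $s_j$, and nearly constant in the later ones.

By continuity of translations in $L^1$, the average of length $N_j$ is as close as we wish in $L^1$ to a product of $q$ of the above expectations. The $j$th is of the third kind, and all the others equal $1$. Hence the maximal average is $\gtrsim q$ on a set of measure $\gtrsim1$.

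On the other hand, $\|g_i\|_1=1$ and $g_i\le q^q$. So $g_i$ has norm $\lesssim(q\log q)^\alpha$ in $L(\log L)^\alpha$. If $k\alpha<1$, Lemma \ref{trans}(b) applies with $q=2^l$.

\emph{Divergence in (iii).} Call a minimal dependent set of rows a circuit. Suppose first that the relation of some circuit $I$ has coefficient sum zero. Then $x$ is not in the span of $\{L_i\}_{i\in I}$, so these forms vanish at a rational point with $x\ne0$. Let $\Gamma$ consist of this point and the origin. Lemma \ref{crit} gives divergence for $p<|I|/(|I|-1)$.

Suppose now that all circuits have nonzero coefficient sum. A block $B$ with dependent forms then properly contains a circuit $C$. Since $B$ is a block, there is a minimal $D\subset B\setminus C$ whose span meets the span of $C$ nontrivially. By minimality, the rows in $D$ are independent and the intersection is a line.

The relations among the rows in $I=C\cup D$ therefore form a plane. It is spanned by the relation of $C$ and by a second relation that involves all of $D$ and some, but not all, of $C$. In particular, three of the coordinate functionals on this plane are pairwise nonproportional, say those with indices $1,2,3$.

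Choose a basis $(c_i),(e_i)$ of the plane with $\sum c_i=0$ and $\sum e_i=1$. A nonzero relation that vanishes at some index of $I$ belongs to a circuit, so all $c_i\ne0$. Thus the ratios $\lambda_i=e_i/c_i$, $i=1,2,3$, are distinct, say $\lambda_1<\lambda_2<\lambda_3$.

The only constraint on the values $(L_i)_{i\in I}$ is $\sum c_iL_i=0$, and we have $x=\sum e_iL_i$. Let $\Gamma$ consist of four points with
$$c_1L_1,\ c_2L_2\in\{0,1\},\qquad c_3L_3=-c_1L_1-c_2L_2,$$
and $L_i=0$ for the other $i\in I$. Then $x=(\lambda_1-\lambda_3)c_1L_1+(\lambda_2-\lambda_3)c_2L_2$ takes four values, while $L_1,L_2,L_3$ take $2,2,3$ values. Here $d=|I|-2$. Lemma \ref{crit} gives divergence for
$$p<1+\frac{1-\log_43}{|I|-2},$$
and $1-\log_43>1/5$.
\end{proof}

In general position, \eqref{rank} follows from the conditions $p_i>1$ and $\sum1/p_i<m+1$. The second condition is optimal. For $n=3$ and $m=1$, this negative statement goes back to Christ \cite{Ch}.

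\begin{theorem}\label{sharp}
Let $n\ge m+2$. For almost every real $n\times m$ matrix $A$, the operator $T^*_A$ is unbounded whenever $\sum1/p_i>m+1$. Moreover, for every $\Theta>m+1$ there is an integer matrix in general position for which the conclusion of Lemma \ref{crit} holds whenever $\sum1/p_i\ge\Theta$.
\end{theorem}

\begin{proof}
Write $a_i=\zeta_i-\xi$, with $\zeta_i,\xi\in\R^m$, and put $x=t_0+\xi\cdot t$. Then $L_i=t_0+\zeta_i\cdot t$.

Let $D_k$ be the number of monomials of degree at most $k$ in the entries of $\zeta_1,\dots,\zeta_n$, so that $D_{k+1}/D_k\to1$. Form $\Gamma$ by letting each of $t_0,\dots,t_m$ range over the combinations of these monomials with coefficients in $\{1,\dots,H\}$. Then
$$|L_i(\Gamma)|\le((m+2)H)^{D_{k+1}},$$
while $x$ runs through $H^{(m+1)D_k}$ distinct polynomials in $(\zeta,\xi)$.

Choose integer $\zeta,\xi$ at which these polynomials take distinct values and $A$ is in general position. For large $k$ and $H$, each bracket in Lemma \ref{crit} is at least $\frac m{m+1}-o(1)$. This proves the second assertion.

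For the first we use a theorem of Kleinbock and Margulis \cite{KM}. Take $D$ distinct monomials, including $1$. At almost every real point, their nonzero integer combinations with coefficients at most $H$ in size have absolute value $\gtrsim H^{-D}$. So for almost every $(\zeta,\xi)$ the points of $x(\Gamma)$ are $\gtrsim\varrho$ apart, where $\varrho=H^{-(m+1)D_k}$.

Let $f_i$ be the indicator of the $C\varrho$-neighborhood of $L_i(\Gamma)$. Then $T_A^*(f_1,\dots,f_n)\gtrsim(\varrho/H)^m$ on the $\varrho$-neighborhood of $x(\Gamma)$, which has measure $\gtrsim1$. Boundedness would imply
$$(\varrho/H)^m\lesssim_k(H^{D_{k+1}}\varrho)^{\sum1/p_i}.$$
Letting $H\to\infty$ and then $k\to\infty$ gives $\sum1/p_i\le m+1$.
\end{proof}

We finish with the two classical families.

\begin{theorem}\label{examples}
Furstenberg's averages with $n\ge3$ functions in $L^p$ satisfy the maximal inequality for $p>n/2$. They diverge for $1\le p<cn/\log\log n$, where $c>0$ is absolute. The averages on cubes with $m\ge3$ converge on $L^p$ for $p>\frac{2^m-1}{m+1}$, and diverge for $1\le p<\frac{2^{m-1}}m$.
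\end{theorem}

\begin{proof}
The first claim is a case of \eqref{rank}. For the second we adapt the quadratic residue construction of Green and Ruzsa \cite{GR}. Let $Q$ be the product of the first $k=\lceil20\log n\rceil$ odd primes, and let
$$\Gamma=\{(x,\ x^2\bmod Q):0\le x<Q\}.$$
Modulo an odd prime $q\nmid i$, the polynomial $x+ix^2$ takes $(q+1)/2$ values. At most $\log n$ odd primes divide $i$. Therefore
$$|L_i(\Gamma)|\le(n+1)Q(2/3)^{k-\log n}\le Qe^{-k/4}.$$
Since $\log Q\lesssim k\log k$, Lemma \ref{crit} applies.

An affine subspace of dimension $j$ contains at most $2^j$ vertices of the cube, and $\frac{2^j}{j+1}\le\frac{2^m-1}{m+1}$ for $j<m$. So \eqref{rank} holds in the stated range, and convergence follows from the bounded case \cite{As}. For divergence, let $I$ consist of the $2^{m-1}$ rows with first entry $1$, and take $\Gamma=\{0,(1,-1,0,\dots,0)\}$.
\end{proof}

\begin{remark}
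The divergence ranges in \cite{De} are $p<1.27\dots$ for Furstenberg's averages, whatever $n\ge3$ is, and $p<\frac{2^{m-1}+1}{m+1}$ for cubes. For three functions and rational slopes, Christ \cite{Ch} bounded the single scale operator for some $p<3/2$. We do not know whether the maximal operator shares this gain. Nor do we know the critical $\alpha$ in Theorem \ref{main}(ii).
\end{remark}

\section{Appendix}

We first reduce the number of scales. The chaining in the proof is of Rademacher--Menshov type, and the decomposition of $f$ is a weak regularity lemma for Fourier coefficients.

\begin{lemma}\label{scales}
Let $f,g$ be real and bounded by $1$, and let $0<\delta\le1/2$. To each $x$ in a set $G\subset[0,1)$ assign, measurably, a dyadic interval $I(x)\subset[0,1)$ containing $x$, from a finite collection. Then there is a finite family $\mathcal I$ of dyadic subintervals of $[0,1)$, with $\sum_{I\in\mathcal I}1_I\lesssim\delta^{-C}$, that has the following property. For all $x\in G$ outside a set of measure $\delta$, some $I\in\mathcal I$ containing $I(x)$ satisfies
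$$|S_I(f,g)(x)-S_{I(x)}(f,g)(x)|\le\delta .$$
\end{lemma}

\begin{proof}
Let $\mathcal F_t$ be the dyadic filtration, and let $I_t(x)$ be the atom containing $x$. Write $S_t(x)=S_{I_t(x)}(f,g)(x)$. Put $c=1/100$.

\emph{Claim.} Let $\gamma$ be small. Let $\sigma_1\le\tau_1\le\sigma_2\le\dots\le\tau_K$ be bounded stopping times, with $K\le\gamma^{-1-c}$. Let $G_k$ be disjoint sets whose conditional probabilities given $\mathcal F_{\sigma_k}$ and given $\mathcal F_{\tau_k}$ are at most $\gamma$. If $|S_{\sigma_k}-S_{\tau_k}|\ge\gamma^c$ on $G_k$, then $\sum_k|G_k|\lesssim\gamma^c$.

We first deduce the lemma. Let $\nu(x)$ be the level of $I(x)$, and put
$$Z_t=\sum_{s\le t}\mathbb P(G\cap\{\nu=s\}\mid\mathcal F_s),\qquad\sigma^j_k=\min\{t:Z_t\ge k2^{-j}\}.$$
Here an empty minimum means a fixed level beyond all values of $\nu$. Since $\E Z_\infty\le1$, we may discard the points where $Z_\infty>4/\delta$.

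For $x\in G$, let $\nu_j(x)$ be the largest of the $\sigma_k^j(x)$ not exceeding $\nu(x)$. Then $\nu_j=\nu$ a.e.\ for large $j$. If $\nu_j\ne\nu_{j+1}$, there is a unique $k$ with
$$\nu_j=\sigma^{j+1}_{2k}<\sigma^{j+1}_{2k+1}=\nu_{j+1}\le\nu<\sigma^{j+1}_{2k+2}.$$
The increments of $Z$ strictly between the two outer times total at most $2^{-j}$. So this event has conditional probability at most $2^{-j}$ at each of the times $\sigma^{j+1}_{2k}$ and $\sigma^{j+1}_{2k+1}$.

Choose $j_0$ so that $2^{-cj_0}$ is a small multiple of $\delta$. Apply the Claim with $\gamma=2^{-j}$, for each $j\ge j_0$, and sum. We get $|S_{\nu_{j_0}}-S_\nu|\le\delta$ outside a set of measure $\delta$. It remains to take for $\mathcal I$ the atoms at the times $\sigma_k^{j_0}$, $k\le2^{j_0+2}/\delta$.

\emph{Proof of the Claim.} Put $\varepsilon=\gamma^c$, $\eta=\gamma^{1/4}$ and $e(y)=e^{2\pi iy}$. Write $\E_J$ and $\|\cdot\|_J$ for the normalized mean and $L^2$ norm on $J$. For dyadic $J$, let $u_J$ minimize $\|u\|_J$ subject to
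$$\sup_\xi|\E_J(f-u)e(-\xi\,\cdot)|\le\eta .$$
Then $u_J$ is real and $\|u_J\|_J\le1$. By Lagrange duality, $u_J(y)=\int e(\xi y)\,d\mu_J(\xi)$, with
$$\eta\|\mu_J\|=\E_J(f-u_J)u_J\le1 .$$
If $J$ is partitioned into dyadic intervals $P$, the function equal to $u_P$ on each $P$ satisfies the constraint for $J$. By convexity,
\begin{equation}\label{energy}
\sum_P|P|\,\|u_P-u_J\|_P^2\le\sum_P|P|\,\|u_P\|_P^2-|J|\,\|u_J\|_J^2 .
\end{equation}

Fix a final level beyond all the stopping times, and build a family $\mathcal J$ starting from $[0,1)$. The children of $J\in\mathcal J$ are the maximal dyadic $P\subsetneq J$ that either satisfy $\|u_P-u_J\|_P>c_0\varepsilon$ or lie at the final level. Summing \eqref{energy} gives $\sum_{J\in\mathcal J}|J|\lesssim\varepsilon^{-2}$.

On a child $P$ of $J$, with dyadic parent $\widehat P$, write
$$f=u_J+s_J+r_J,\qquad s_J=u_{\widehat P}-u_J,\qquad r_J=f-u_{\widehat P}.$$
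Then
\begin{equation}\label{unif}
\begin{gathered}
\|s_J\|_P\le2c_0\varepsilon,\qquad\|r_J\|_P\lesssim1,\qquad|r_J|\lesssim\eta^{-1},\\
\sup_\xi|\E_P\,r_J\,e(-\xi\,\cdot)|\lesssim\eta^{1/2}.
\end{gathered}
\end{equation}
For the last bound, mollify $1_P$ at scale $\eta|P|$. The normalized $L^2$ error is $O(\eta^{1/2})$, and the Fourier transform of the mollified function has $L^1$ norm $O(\eta^{-1/2})$.

Call a dyadic $I$ exceptional if $C_2I$ contains an endpoint of some $J\in\mathcal J$ with $|J|\ge\eta^3|I|$. Here $C_2$ exceeds all the dilation constants used below. The exceptional intervals have total length $\lesssim\eta^{-3}\varepsilon^{-2}$. Assign every other $I$ to the smallest $J\in\mathcal J$ containing it. Then $C_2I\subset J$, and every child of $J$ that meets $C_2I$ is shorter than $\eta^3|I|$.

On $G_k$ we have $\sigma_k<\tau_k$, so a given interval serves as $I_{\sigma_k}$ or $I_{\tau_k}$ for at most two values of $k$. Discard the points of $G_k$ where one of these two intervals is exceptional. This costs $O(\gamma\eta^{-3}\varepsilon^{-2})$.

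Discard also the points where the two intervals are assigned to different $J$. This event is $\mathcal F_{\tau_k}$-measurable, and at each point it occurs for at most $\sum_J1_J$ values of $k$. So the cost is $O(\gamma\varepsilon^{-2})$.

On what remains we use the decomposition of $f$. The part $s_J$ contributes at most $\varepsilon/2$ to the jump, if $c_0$ is small.

For the part $u_J$, we have
$$S_I(u_J,g)(x)=\int e(\kappa\xi x)\,\E_I[e(b\xi\,\cdot)g]\,d\mu_J(\xi).$$
For each $\xi$, the means form a martingale bounded by $1$. Its increment from $\sigma_k$ to $\tau_k$ is $\mathcal F_{\tau_k}$-measurable, and these increments are orthogonal. Hence the jumps of this part, integrated over $G_k$ and summed in $k$, are at most
\begin{equation}\label{str}
\gamma K^{1/2}\sum_J\|\mu_J\|\,|J|\lesssim\gamma K^{1/2}\eta^{-1}\varepsilon^{-2}.
\end{equation}

For $r=r_J$ we estimate the averages at the times $\sigma_k$ and at the times $\tau_k$ separately. In either case we have intervals $I$ assigned to $J$, and disjoint sets $G_I\subset I$ with $|G_I|\le\gamma|I|$. Summed over all $J$, these intervals have total length at most $K$. By duality,
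$$\sum_I\int_{G_I}|S_I(r,g)|\le|J|^{1/2}\|D_J\|_2,$$
where $D_J$ is defined as in Lemma \ref{moments}, with $r$ in place of $f$ and with a sign depending on $x$. Expanding the square gives $\|D_J\|_2^2\le2\sum_IX_I$, where
$$X_I=\frac1{|I|}\int_{G_I}\sum_{I'\subset I}\int_{G_{I'}}\big|\E_{w\in I'}\,r(bw+\kappa x)\,r(bw+\kappa z)\big|\,dx\,dz .$$

Put $z=x+h$ and $\mathcal B=\{CI'\}$. On each child $P$, let $H_h=|\E_P\,r(\cdot)r(\cdot+\kappa h)|$. The inner mean is $\lesssim M_{\mathcal B}H_h(x)+\eta$, since the two incomplete children at its ends contribute $O(\eta^3\eta^{-2})$. By Cauchy--Schwarz and \eqref{FS} with $p=2$,
$$X_I\lesssim\eta|G_I|+\big(|G_I|\,Y_I/|I|\big)^{1/2},$$
where
$$Y_I=\int_{|h|\le|I|}\int H_h(y)^2\,M_{\mathcal B}[1_{G_I}(\cdot+h)](y)\,dy\,dh .$$

For each child $P$ meeting $CI$, split the range of $h$ into intervals $R$ of length $|P|$. The members of $\mathcal B$ that meet $P$ are longer than $P$. So on $P\times R$ the maximal function in $Y_I$ is $\lesssim\inf_{P+R}M1_{G_I}$. Also, Plancherel's theorem and \eqref{unif} give $\int_RH_h^2\,dh\lesssim\eta\int_{P+\kappa R}r^2$ on $P$. Therefore
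\begin{align*}
Y_I&\lesssim\eta\sum_{P,R}\int_{P+\kappa R}r^2\int_{P+R}M1_{G_I}\\
&\lesssim\eta\int_{CI}r(y)^2\int M1_{G_I}(z)\sum_P1_{CP}\Big(\frac{y-\kappa z}b\Big)\,dz\,dy .
\end{align*}
Apply H\"older's inequality in $z$ with exponent $q=\log(1/\gamma)$, together with \eqref{dil} and the maximal theorem. This gives $Y_I\lesssim\eta\gamma\log^2(1/\gamma)|I|^2$, and so $X_I\lesssim\eta^{1/2}\gamma\log(1/\gamma)|I|$. By Cauchy--Schwarz in $J$, the parts $r_J$ contribute at most a constant times
\begin{equation}\label{uni}
\varepsilon^{-1}\big(\eta^{1/2}\gamma K\log(1/\gamma)\big)^{1/2}.
\end{equation}

The discarded measure, \eqref{str} and \eqref{uni} are all $O(\gamma^{2c})$. Chebyshev's inequality at height $\varepsilon/2$ proves the Claim.
\end{proof}

Part (a) of the next lemma is Calder\'on's argument. Part (b) is a variant of the transference in \cite{De}.

\begin{lemma}[Transference]\label{trans}
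Let $A$ be an integer matrix.

(a) Suppose that $A$ is free, $\|f_i\|_{L^1({\bf X})}\le\beta_i$, $\|f_i\|_\infty\le H_i$ and $0<\delta<1$. Then, outside a set of measure $O(\delta)$,
$$T^*_{A,{\bf X}}(f_1,\dots,f_n)\lesssim\prod_i\delta^{-2}\beta_i\log^{\alpha_0}(2+H_i/\beta_i).$$

(b) Let each $Y_i$ be a space $L^p$ or $L(\log L)^\alpha$. Suppose that for each large $l$ some ergodic system carries bounded $g_i\ge0$, with $\|g_i\|_{Y_i}\le1$, whose maximal average exceeds $l^{2n+1}$ on a set of measure $\gtrsim1$. Then every aperiodic ergodic system carries $f_i\in Y_i$ for which \eqref{avg} has upper limit $\infty$ a.e.
\end{lemma}

\begin{proof}
(a) Restrict to lengths $N\le N_0$, and let $R\gg N_0$. For $x\in X$, let $F_i$ equal $f_i(T^kx)$ on $[k-\frac12,k+\frac12)$ for $|k|\le2R$, and zero elsewhere. For $|k|\le R$, the restricted maximal function at $T^kx$ is $\lesssim T_A^*(F_1,\dots,F_n)$ on $[k-\frac14,k+\frac14]$.

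For $x$ outside a set of measure $n\delta$, we have $\|F_i\|_1\le5R\beta_i/\delta$ for all $i$. Apply Proposition \ref{endpoint} with $s=\delta R$, integrate in $x$, and let $N_0\to\infty$.

(b) Finitely many lengths suffice for each $l$. By Birkhoff's theorem, a long orbit segment nearly reproduces both the norms and the measure of the level set. Copy this segment onto a Rokhlin tower in the given system. We obtain $f_{i,l}\ge0$ of norm at most $2$, whose maximal average exceeds $l^{2n+1}$ on a set $X_l$ of measure $\gtrsim1$. Put
$$f_i=\sum_l\sum_{j\in\Z}l^{-2}2^{-|j|}f_{i,l}\circ T^j .$$
The averages of the $f_i$ are unbounded on every translate of $\limsup X_l$. By ergodicity, these translates cover almost all of $X$. Each individual average is finite a.e., so the upper limit is $\infty$.
\end{proof}

\begin{lemma}\label{bounded}
If $A$ is a free integer matrix, \eqref{avg} converges on $L^\infty$.
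\end{lemma}

\begin{proof}
We may assume that the system is ergodic. By approximation, it suffices to treat
$$N^{-m}\sum_t\chi(t/N)\prod_if_i(T^{a_i\cdot t}x),\qquad\chi\in C_c^\infty(\R^m).$$
There is a finite index sublattice of $\Z^m$ that splits into one summand for each block and one on which all rows vanish. Split $t$ into its cosets, which only translates the $f_i$, and approximate $\chi$ by sums of tensor products. This reduces us to a single block, of size $k$ and rank $m$.

For $k=1$ we use Birkhoff's theorem, and for $k=2$ Bourgain's double recurrence theorem \cite{Bo}. In both cases the weight is handled by summation by parts.

Let $k\ge3$, and put $\phi_i(j)=f_i(T^jx)1_{|j|\le CN}$. With integer $c_i$ in \eqref{circuit}, the map $t\mapsto(a_i\cdot t)_i$ identifies $\Z^m$ with a finite index subgroup of $\{j:\sum c_ij_i=0\}$. Expanding $\chi$ and this subgroup into characters bounds the average by a constant times
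$$N^{1-k}\sup_{\xi_1,\dots,\xi_k}\int_0^1\prod_i|\widehat{\phi_i}(c_i\xi+\xi_i)|\,d\xi\lesssim N^{-1}\min_i\|\widehat{\phi_i}\|_\infty .$$
By the uniform Wiener--Wintner theorem \cite{Bo}, this tends to zero a.e.\ if some $f_i$ is orthogonal to all eigenfunctions. If all $f_i$ are eigenfunctions, convergence is immediate. Approximating one function at a time in $L^1$, and controlling the error by Birkhoff's theorem, finishes the proof.
\end{proof}

\end{document}
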